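\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ce}{\mathcal{C}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

\title{Site percolation at parameter $1/2$ on circle packings and planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Peled proved that for a small universal $p>0$, site percolation with parameter $p$ on a circle packing has no open path to infinity, and conjectured that $p=1/2$ is admissible. The conjecture is proved for packings of bounded degree, together with the conjectured uniform exponential decay at every $p<1/2$. Both ranges of $p$ are optimal. The method also gives: (i) On every finite planar graph, whatever its degrees, connection probabilities at $p=1/2$ are exponentially small in the effective resistance. In particular, no recurrent planar graph percolates at $1/2$. (ii) Every transient simple plane triangulation of bounded degree percolates at $1/2$, as conjectured by Benjamini. The main tool is a second moment inequality for percolation contours, valid on all finite simple triangulations of the sphere.
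\end{abstract}

\maketitle

\section{Introduction}

In \emph{site percolation with parameter $p$} on a graph $G$, each vertex is \emph{open} with probability $p$ and \emph{closed} otherwise, independently of the others. The connected components of open vertices are called \emph{clusters}, and $p_c(G)$ is the threshold for the appearance of an infinite one. On a planar triangulation, open paths are blocked precisely by closed paths, and at $p=1/2$ the two states are interchangeable. On the triangular lattice this leads to $p_c=1/2$~\cite{K82}. The classical arguments use the symmetries of the lattice, and it is natural to ask what survives without them.

Benjamini~\cite{B18} suggested that the behavior at $p=1/2$ is governed by the conformal type of the graph. He conjectured that transient plane triangulations of bounded degree percolate at $1/2$, and asked whether recurrent ones do not. Peled~\cite{P20} proved both statements with $1/2$ replaced by universal constants, close to $1$ and to $0$ respectively. He derived them from his main theorem, by which percolation with a small universal parameter on a circle packing never reaches infinity, and he conjectured that this theorem holds at $1/2$.

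The strongest subsequent result in this direction that we know of is due to Glazman, Harel and Zelesko~\cite{GHZ25}. They showed that for $p\le 1/2$, a locally finite planar graph has either zero or infinitely many infinite clusters; see Li~\cite{L26} for extensions beyond $1/2$. This excludes percolation at $1/2$ whenever infinitely many clusters can be ruled out separately, as they do for unimodular, invariantly amenable planar graphs. It does not settle the matter for an individual packing or recurrent graph. On the transient side, Georgakopoulos and Panagiotis~\cite{GP18} bounded by $1/2$ the \emph{bond} percolation threshold of the triangulations in Benjamini's conjecture.

We prove Peled's theorem with the optimal parameter $1/2$ for all circle packings of bounded degree (Theorem~\ref{thm:packing}), assuming no symmetry or stationarity. We also bound connection probabilities on arbitrary planar graphs in terms of effective resistance (Theorem~\ref{thm:resistance}), and settle Benjamini's conjecture and question (Corollary~\ref{cor:type}). Unlike Peled's theorem, Theorem~\ref{thm:packing} needs a hypothesis on the degrees, and we do not prove his conjecture for completely general packings.

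\section{Results}

All graphs are simple, and cycles do not repeat vertices. We write $\P_p$ for the law of site percolation with parameter $p$, and $\P:=\P_{1/2}$.

\subsection{Circle packings}

By a circle packing we mean a family $\S$ of closed disks in $\R^2$ of positive radii whose interiors are pairwise disjoint. Accumulation points are allowed. We regard $\S$ as a graph in which tangent disks are adjacent. For $s_0\in\S$, let $E(s_0,r)$ be the event that a finite path of open disks leads from $s_0$ to a disk at Euclidean distance at least $r$ from $s_0$. Let $E(s_0,\infty)$ be the event that there is an open path $s_0,s_1,\dots$ along which the distance from $s_0$ tends to infinity.

\begin{thm}\label{thm:packing}
For every $\Delta\ge1$ and $0<p<1/2$ there are $\beta(\Delta)>0$ and $f(p,\Delta)>0$ with the following property. Let $\S$ be a circle packing with degrees at most $\Delta$ and let $s_0\in\S$. Then
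\begin{equation}\label{eq:main1}
\P_{1/2}(E(s_0,\infty))=0 .
\end{equation}
If in addition $D:=\sup_{s\in\S}\diam(s)$ is finite, then for all $r>0$,
\begin{equation}\label{eq:main2}
\P_{1/2}(E(s_0,r))\le 2\Big(\frac Dr\Big)^{\beta(\Delta)}
\qquad\text{and}\qquad
\P_{p}(E(s_0,r))\le \exp\Big(-f(p,\Delta)\frac rD\Big).
\end{equation}
\end{thm}

This proves Conjectures 8.1 and 8.2 of~\cite{P20} for packings of bounded degree, with a rate depending on the degree bound. It includes the packings with radii bounded away from zero and infinity, which are singled out there as an open case. The triangular lattice shows that \eqref{eq:main1} fails for parameters above $1/2$ and that exponential decay fails at $1/2$. For \eqref{eq:main1} we only need the degrees to be bounded on average, in the sense that
\begin{equation}\label{eq:average}
\liminf_{R\to\infty}\ \frac1{R^2}\sum_{s\subset B(0,R)}\deg(s)\rad(s)^2<\infty ,
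\end{equation}
where $B(x,R)$ is the closed Euclidean ball.

The theorem identifies the threshold of a large class of packings, as predicted in \cite[Section 8.3]{P20}. Say that $\S$ \emph{triangulates the plane} if the segments joining the centers of tangent disks cut $\R^2$ into triangles, with each bounded set meeting finitely many of them.

\begin{cor}\label{cor:pc}
If $\S$ triangulates the plane and has bounded degrees and radii bounded above, then $p_c(\S)=1/2$, and almost surely there is no infinite cluster at $p=1/2$.
\end{cor}

\subsection{Effective resistance}

For a real function $\phi$ on the vertices of a finite graph, put $\En(\phi):=\sum_{xy}(\phi(x)-\phi(y))^2$, summing over undirected edges. The \emph{effective conductance} and \emph{effective resistance} between a vertex $a$ and a set $B\not\ni a$ are
\[
\Ce(a,B):=\min\{\En(\phi):\ \phi(a)=0,\ \phi|_B=1\},\qquad \Res(a,B):=1/\Ce(a,B).
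\]
Write $a\leftrightarrow B$ if an open path joins $a$ to $B$. The next result has no degree assumption.

\begin{thm}\label{thm:resistance}
There is a universal $c>0$ such that for every finite planar graph, every vertex $a$ and every set of vertices $B\not\ni a$,
\[
\P_{1/2}(a\leftrightarrow B)\le e^{-c\,\Res(a,B)} .
\]
\end{thm}

A path graph shows that the exponential form cannot be improved.

\subsection{Recurrent and transient graphs}

A \emph{plane triangulation} is an infinite, locally finite, one-ended planar triangulation. It can be drawn so that its faces cover $\R^2$ and each bounded set meets finitely many of them.

\begin{cor}\label{cor:type}
Consider site percolation with parameter $1/2$ on a graph $G$.
\begin{enumerate}
\item If $G$ is a connected, locally finite, recurrent planar graph, then almost surely there is no infinite cluster.
\item If $G$ is a transient plane triangulation of bounded degree, then almost surely there is an infinite cluster.
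\end{enumerate}
\end{cor}

Thus a plane triangulation of bounded degree percolates at $1/2$ if and only if it is transient. Part (2) is \cite[Conjecture 2.1]{B18}. Part (1) answers Benjamini's converse question, and also the question of \cite[Section 8.5]{P20} on general recurrent planar graphs, which was posed there even for small $p$. We further obtain \cite[Conjecture 2.2]{B18} for finite tilings of bounded degree.

\begin{cor}\label{cor:tiling}
Tile the unit square by finitely many squares, no four sharing a point and each touching at most $\Delta$ others. At $p=1/2$, the probability of an open left-right crossing is bounded below by a positive constant depending only on $\Delta$.
\end{cor}

\subsection{The method}

We start from the color switching argument of Aizenman, Duplantier and Aharony~\cite{ADA99} and Smirnov~\cite{S01}; see also~\cite{KS21}. As Beffara~\cite{Be08} observed, it is valid on every triangulation. It gives the three-arm probabilities between two faces a symmetry of order three. Our observation is that these probabilities also form a \emph{positive semidefinite} matrix, since being joined by three arms is an equivalence relation. The two facts together bound the relevant part of the matrix by twice its diagonal (Section~\ref{sec:contours}). Section~\ref{sec:cycles} turns this into a bound on the probability of a separating cycle, from which the results above are deduced.

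\section{An inequality for contours}\label{sec:contours}

In this section $T$ is a finite simple triangulation of the sphere with at least four vertices, and $p=1/2$. Recall that a \emph{block} of a graph is a bridge or a maximal $2$-connected subgraph. Two distinct edges lie in the same block if and only if they lie on a common cycle.

For a directed edge $e=(x,y)$, let $t(e)$ be the face on its left. We call the third vertex $z$ of $t(e)$ the \emph{apex} of $e$, and set $\rho e:=(y,z)$. Thus $\rho$ rotates the three directed edges of each face. Call $e$ \emph{active} if $x$ and $y$ are open and $z$ is closed. Write $e\sim f$ if
\begin{itemize}
\item $e$ and $f$ are both active,
\item their underlying edges lie in the same block of the open subgraph, and
\item their apexes are joined by a closed path.
\end{itemize}
This is an equivalence relation on the active edges. Its classes are called \emph{contours}.

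\begin{prop}\label{prop:key}
Let $g$ be a real function on the directed edges of $T$ such that $g(e)+g(\rho e)+g(\rho^2e)=0$ for all $e$. Then
\[
\E\sum_{\text{contours }\ell}\Big(\sum_{e\in\ell}g(e)\Big)^2\ \le\ \frac14\sum_e g(e)^2 .
\]
\end{prop}

No relation between $g(x,y)$ and $g(y,x)$ is assumed. The proof rests on the following form of color switching.

\begin{lemma}\label{lem:switch}
If $t(e)\ne t(f)$, then $\P(e\sim f)=\P(\rho e\sim\rho^{-1}f)$.
\end{lemma}

\begin{proof}
Let $e=(x,y)$ and $f=(x',y')$ have apexes $z,z'$ and faces $t,t'$. Denote the two states by $\mathsf o$ and $\mathsf c$. Let $A(\sigma_1,\sigma_2,\sigma_3)$ be the event that there are three vertex-disjoint paths
\[
\gamma_1\colon x\to y',\qquad \gamma_2\colon y\to x',\qquad \gamma_3\colon z\to z',
\]
with all vertices of $\gamma_i$ in state $\sigma_i$. A path may consist of a single vertex.

We first check that $\{e\sim f\}=A(\mathsf o,\mathsf o,\mathsf c)$. Given such paths, either $f$ is the reversal of $e$, or $\gamma_1,\gamma_2,e,f$ form an open cycle. In both cases $e\sim f$. Conversely, let $e\sim f$, so that $\gamma_3$ exists. If $f$ is the reversal of $e$, take $\gamma_1,\gamma_2$ to be single vertices. Otherwise an open cycle passes through both edges. It avoids $\gamma_3$, so $t$ and $t'$ lie on the same side of it. Hence $e$ and $f$ induce the same orientation of the cycle, and deleting them leaves $\gamma_1$ and $\gamma_2$.

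Applying this to $\rho e=(y,z)$ and $\rho^{-1}f=(z',x')$ gives $\{\rho e\sim\rho^{-1}f\}=A(\mathsf c,\mathsf o,\mathsf o)$. Since reversing all states preserves $\P$, it remains to show that
\begin{equation}\label{eq:switch}
\P(A(\mathsf o,\mathsf o,\mathsf c))=\P(A(\mathsf o,\mathsf c,\mathsf c)).
\end{equation}

Call an edge \emph{mixed} if its endpoints have different states. Each face has zero or two mixed edges, so the duals of the mixed edges form disjoint cycles. If $x$ is open and $z$ is closed, leave $t$ across $zx$ and follow this dual cycle until it first enters $t$ or $t'$. Let $W$ be the set of endpoints of the edges crossed. The exploration reveals only the states in $W$, so given its outcome, the other states are independent and uniform.

Let $I$ be the event that $x,y'$ are open, $z,z'$ are closed, and the exploration ends by entering $t'$ across $y'z'$. We claim that for either state $\sigma$,
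\begin{equation}\label{eq:explore}
A(\mathsf o,\sigma,\mathsf c)=I\cap\{\text{some path in state $\sigma$ from $y$ to $x'$ avoids }W\}.
\end{equation}
This gives \eqref{eq:switch} by conditioning on the exploration.

The open endpoints of consecutive crossed edges are equal or adjacent, and so are the closed ones. Hence on $I$ the set $W$ contains suitable paths $\gamma_1$ and $\gamma_3$, which proves the inclusion $\supset$.

For the other inclusion, take paths $\gamma_1,\gamma_2,\gamma_3$ realizing $A(\mathsf o,\sigma,\mathsf c)$. If $\gamma_1$ and $\gamma_3$ are single vertices, then the first edge crossed is $y'z'$ and $W=\{x,z\}$, as required. Otherwise $\gamma_1$, $y'z'$, $\gamma_3$, $zx$ form a cycle $\Gamma$ whose only mixed edges are $zx$ and $y'z'$. The path $\gamma_2$ lies strictly on one side of $\Gamma$. So do the interiors of $t$ and $t'$, since $y,x'\in\gamma_2$. The exploration enters the other side across $zx$, and can leave that side only across $y'z'$. Thus $I$ occurs and $W$ avoids $\gamma_2$.
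\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For any real function $h$ on directed edges, let
\[
Q(h):=\E\sum_{\ell}\Big(\sum_{e\in\ell}h(e)\Big)^2=\sum_{e,f}\P(e\sim f)\,h(e)h(f).
\]
The first expression shows that $Q(h)\ge0$. We have $\P(e\sim e)=1/8$, and two different directed edges with the same left face are never both active. Therefore
\[
Q(h)=\tfrac18\|h\|^2+K(h,h),\qquad K(h,h'):=\sum_{t(e)\ne t(f)}\P(e\sim f)\,h(e)h'(f),
\]
where $\|\cdot\|$ is the $\ell^2$ norm. Define the orthogonal operator $(Uh)(e):=h(\rho e)$. Lemma~\ref{lem:switch} says that $K(Uh,h')=K(h,Uh')$. The same identity then holds for
\[
J:=(U-U^2)/\sqrt3 .
\]
As $U^3=1$, the operator $J$ is antisymmetric and $J^2=(U+U^2-2)/3$. The hypothesis on $g$ gives $J^2g=-g$. Hence $\|Jg\|=\|g\|$ and $K(Jg,Jg)=K(g,J^2g)=-K(g,g)$. It follows that
\[
Q(g)+Q(Jg)=\tfrac14\|g\|^2 ,
\]
and we conclude since $Q(Jg)\ge0$.
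\end{proof}

To apply the proposition we need to recognize some contours. We use the standard fact that in a triangulation, two closed vertices which are not joined by a closed path are separated by an open cycle.

\begin{lemma}\label{lem:contour}
Let $B$ be a $2$-connected block of the open subgraph, and let $F$ be a face of $B$ with a vertex of $T$ in its interior. Then the cycle $\gamma$ bounding $F$, oriented with $F$ on its left, is a contour.
\end{lemma}

\begin{proof}
If the apex of some $e\in\gamma$ were open, the boundary of $t(e)$ would belong to $B$. Then $F=t(e)$, contrary to assumption. So all edges of $\gamma$ are active, and their apexes are interior to $F$.

Suppose that the apexes of $e,f\in\gamma$ are separated by an open cycle $\Gamma$. Then $\Gamma$ separates $t(e)$ from $t(f)$. If $\Gamma$ shares at least two vertices with $B$, then $\Gamma\subset B$ by maximality, and $F$ lies on one side of $\Gamma$. If it shares at most one, then the curve $\gamma\setminus\Gamma$ is connected and contains the interiors of $e$ and $f$. In both cases $t(e)$ and $t(f)$ are on the same side of $\Gamma$, a contradiction. Thus $e\sim f$.

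Finally, suppose that $f\sim e$ with $e\in\gamma$. Then $f$ is an edge of $B$, and its apex is in $F$ because closed paths avoid $B$. Hence $t(f)\subset F$ and $f\in\gamma$.
\end{proof}

\section{Separating cycles}\label{sec:cycles}

A \emph{form} on a plane graph is a function $\theta$ on directed edges with $\theta(y,x)=-\theta(x,y)$. Its \emph{energy} is the sum of $\theta^2$ over undirected edges. Its \emph{circulation} around a face is its sum along the boundary walk having that face on the left.

\begin{prop}\label{prop:cycle}
Let $H$ be a finite connected plane graph with distinct faces $f_1,f_2$. Let $\theta$ be a form with circulation $1$ around $f_1$, circulation $-1$ around $f_2$, and circulation $0$ around all other faces. Then
\[
\P(\text{some open cycle separates $f_1$ from $f_2$})\le16\sum_{xy}\theta(x,y)^2 .
\]
\end{prop}

\begin{proof}
The constraints on $\theta$ are linear with integer coefficients, so by approximation we may take $\theta$ rational. Let $N$ be a large integer for which $\Theta:=N\theta$ is integer valued, and let $\Lambda$ be the energy of $\Theta$. We extend $H$ to a triangulation $T$. In the first three steps we also extend $\Theta$, so that every new triangle has circulation zero.

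\emph{Step 1.} We line the faces as in \cite[Lemma 7.4]{P20}. Inside a face with boundary walk $v_1,\dots,v_k$, where necessarily $k\ge3$, draw a new cycle $w_1,\dots,w_k$ and join $w_j$ to $v_j$ and $v_{j+1}$. Set
\[
\Theta(v_j,w_j):=0,\qquad \Theta(w_j,v_{j+1})=\Theta(w_j,w_{j+1}):=\Theta(v_j,v_{j+1}).
\]
Call $(w_j)$ the \emph{inner cycle} of the face. It has the same circulation as the face. This step adds energy $4\Lambda$, of which $2\Lambda$ lies on inner cycles.

\emph{Step 2.} Consider a face other than $f_1,f_2$. As long as its inner cycle has an edge $(u,v)$ with $\Theta(u,v)=d\ge2$, insert a new vertex $w$ inside the cycle, adjacent to $u$ and $v$. Set $\Theta(u,w):=\lfloor d/2\rfloor$ and $\Theta(w,v):=\lceil d/2\rceil$, and reroute the inner cycle through $w$. Since $\lfloor d/2\rfloor^2+\lceil d/2\rceil^2\le\frac59d^2$, the total energy added is at most $2\Lambda\sum_{i\ge1}(5/9)^i=\frac52\Lambda$.

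\emph{Step 3.} Each of these inner cycles now has length $O(N)$, with constants depending on $H$ and $\theta$. Along it, $\Theta$ is the increment of an integer function $\psi$ with steps in $\{-1,0,1\}$. While the cycle is longer than a triangle, choose a vertex on it maximizing $\psi$ and cut it off by joining its two neighbors. Their values differ by at most $1$, and we let $\Theta$ on the new edge be the increment of $\psi$. No edge is duplicated, since the chords left by Step 2 have $|\Theta|\ge2$. This step adds energy $O(N)$.

\emph{Step 4.} For $i=1,2$, place a vertex $n_i$ in $f_i$ and join it to all vertices of the inner cycle. This completes a simple triangulation $T$.

Let $g:=\Theta$ on the directed edges not incident to $n_1$ or $n_2$. In a face with directed edges $(u,v),(v,n_i),(n_i,u)$, set $g(v,n_i)=g(n_i,u):=-\Theta(u,v)/2$. Then $g$ satisfies the hypothesis of Proposition~\ref{prop:key}, and
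\[
\sum_e g(e)^2\le2\big(\Lambda+4\Lambda+\tfrac52\Lambda+O(N)\big)+\tfrac12\cdot2\Lambda=16\Lambda+O(N).
\]

Let $q$ be the probability to be bounded. With probability $q/4$, an open cycle of $H$ separates $f_1$ from $f_2$ and both $n_1$ and $n_2$ are closed. On this event, let $B$ be the open block of $T$ containing such a cycle, and let $F$ be the face of $B$ containing $n_1$. Then $n_2\notin F$, and the boundary $\gamma$ of $F$ is a contour by Lemma~\ref{lem:contour}. Adding the circulations of the faces of $T-\{n_1,n_2\}$ inside $F$ gives $\sum_{e\in\gamma}g(e)=N$. Proposition~\ref{prop:key} now yields $N^2q/4\le4\Lambda+O(N)$. Divide by $N^2/4$ and let $N\to\infty$.
\end{proof}

\section{Connection probabilities and effective resistance}\label{sec:resistance}

This section is devoted to Theorem~\ref{thm:resistance}. Throughout, $G$ is a finite planar graph and $p=1/2$. Let $\pi(a,B)$ be the probability that some path from $a$ to $B$ has all its vertices open, except possibly the two endpoints. When $B=\{b\}$ we write $\pi(a,b)$ and $\Ce(a,b)$.

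\subsection{Two terminals}

\begin{lemma}\label{lem:cofacial}
If $G$ remains planar when the edge $ab$ is added, then $\pi(a,b)\le64\,\Ce(a,b)$.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected, and that $a,b$ are non-adjacent, since otherwise $\Ce(a,b)\ge1$. Draw $H:=G+ab$ in the plane. The edge $ab$ borders two distinct faces. Let $\phi$ attain $\Ce(a,b)$. Put $\theta(x,y):=\phi(y)-\phi(x)$ on the edges of $G$, and $\theta(a,b):=0$. The circulation of $\theta$ is $\pm1$ around these two faces and $0$ elsewhere. With probability $\pi(a,b)/4$ there is an open cycle through $ab$, and such a cycle separates the two faces. Apply Proposition~\ref{prop:cycle}.
\end{proof}

For non-adjacent $a,b$, a \emph{crossing} is a path in $G-\{a,b\}$ from a neighbor of $a$ to a neighbor of $b$. The next lemma, and its use to produce alternating crossings, are taken from~\cite{GHZ25}.

\begin{lemma}\label{lem:split}
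Let $a,b$ be non-adjacent, $0<\delta<1$ and $m\ge1$. Suppose that $1-\pi(a,b)\le(\delta/2)^m$. Then the neighbors of $a$, in their cyclic order in a given drawing, can be divided into consecutive intervals $J_1,\dots,J_m$ such that for each $i$, an open crossing starts in $J_i$ with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
Let $u(J)$ be the probability that no open crossing starts in $J$. Harris's inequality gives $u(J\cup J')\ge u(J)u(J')$, and $u\ge1/2$ on single vertices. Let $J_1$ be the shortest initial interval with $u(J_1)\le\delta$. Then $u(J_1)>\delta/2$, so the remaining interval has $u\le(\delta/2)^{m-1}$. Repeat, taking for $J_m$ all that remains.
\end{proof}

\begin{prop}\label{prop:two}
For every $M>0$ there is $c(M)\in(0,1)$ such that, for all non-adjacent vertices $a,b$ of a finite planar graph,
\[
\Ce(a,b)\le M\quad\Longrightarrow\quad\pi(a,b)\le1-c(M).
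\]
\end{prop}

\begin{proof}
First let $M\le1/256$. Let $X$ be the event that at least two clusters of $G-\{a,b\}$ contain crossings. Reveal the clusters of the neighbors of $a$ in $G-\{a,b\}$ one at a time, together with their closed boundaries, and stop when a cluster containing a crossing is found. A second such cluster must consist of unrevealed vertices. Let $G'$ be the graph induced on $a$, $b$ and the unrevealed vertices. Then $G'+ab$ is planar, as $ab$ can be drawn along the crossing already found. The conductance in $G'$ is at most $M$. By Lemma~\ref{lem:cofacial}, $\P(X)\le64M\le1/4$.

Suppose that $1-\pi(a,b)\le2^{-16}$, and apply Lemma~\ref{lem:split} with $m=4$ and $\delta=1/8$. By the symmetry between the states, with probability at least $1/2$ there are open crossings from $J_1,J_3$ and closed crossings from $J_2,J_4$. In that case $X$ occurs. Indeed, an open path from $J_1$ to $J_3$ in $G-\{a,b\}$ would form with $a$ a cycle separating the two closed crossings, although both end next to $b$. This contradicts $\P(X)\le1/4$, so we may take $c(M)=2^{-16}$.

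It remains to pass from $M/2$ to $M$. Put $c':=c(M/2)$, choose $m$ with $2^{-m}<c'/2$, and let $\delta:=c'/(4m)$. Suppose that $\Ce(a,b)\le M$ and $1-\pi(a,b)\le(\delta/2)^m$. Take intervals $J_i$ from Lemma~\ref{lem:split}. Replace $a$ by vertices $a_1,\dots,a_m$ on a small circle around it, with $a_i$ joined to the vertices of $J_i$. Add the reflection of the resulting graph in this circle. We obtain a planar graph $\hat G$ made of two copies sharing the $a_i$. Let $\bar b$ be the reflection of $b$.

If $\phi$ attains $\Ce(a,b)$, use $(1+\phi)/2$ on one copy, $(1-\phi)/2$ on the other, and $1/2$ on the $a_i$. This shows that $\Ce(\bar b,b)\le M/2$ in $\hat G$. On the other hand, $\bar b$ is joined to $b$ whenever some $a_i$ is open and all $2m$ intervals have open crossings in their own copies. Hence
\[
1-\pi(\bar b,b)\le2^{-m}+2m\delta<c',
\]
a contradiction. So we may take $c(M)=(\delta/2)^m$.
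\end{proof}

\subsection{Exponential decay in the resistance}

\begin{lemma}\label{lem:slab}
Let $0<\eta\le1/2$. Suppose that in all finite planar graphs, $\Ce(a,B)\le\eta$ implies $\pi(a,B)\le1-\eta$. Then $\pi(a,B)\le2e^{-\eta^2\Res(a,B)}$ in all finite planar graphs. The same holds if $B$ is restricted to single vertices in both the hypothesis and the conclusion.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected and $B\neq\emptyset$. Let $\phi$ attain $\Ce(a,B)$, and put $\Res:=\Res(a,B)$ and $h:=\Res\phi$. As $h$ is harmonic off $\{a\}\cup B$, every $\psi$ which is constant on $B$ satisfies
\begin{equation}\label{eq:parts}
\sum_{xy}(\psi(y)-\psi(x))(h(y)-h(x))=\psi(B)-\psi(a).
\end{equation}
For each integer $j$ with $1\le j<\eta\Res$, let $A_j:=\{h\le(j-1)/\eta\}$ and $B_j:=\{h>j/\eta\}$. By the maximum principle $A_j$ is connected, and so is $B_j$ when $B$ is a single vertex.

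Let $\psi$ be the truncation of $h$ to the interval $[(j-1)/\eta,j/\eta]$. Then \eqref{eq:parts} gives $\En(\psi)\le1/\eta$. Contract $A_j$ to a vertex, and also $B_j$ in the single vertex case, discarding loops and repeated edges. The new graph is planar, and the test function $\eta\psi-(j-1)$ shows that its conductance from $A_j$ to $B_j$ is at most $\eta$. Thus with probability at least $\eta$, no path joins $A_j$ to $B_j$ through open vertices outside $A_j\cup B_j$.

These events depend on disjoint sets of vertices for different $j$, and each prevents a connection from $a$ to $B$. Hence $\pi(a,B)\le(1-\eta)^{\eta\Res-1}\le2e^{-\eta^2\Res}$.
\end{proof}

By Proposition~\ref{prop:two}, the hypothesis holds for single vertices when $\eta$ is small, as $\Ce(a,b)<1$ forces $a,b$ to be non-adjacent. A connected set can be contracted to a vertex, so there is a universal $c_1>0$ with
\begin{equation}\label{eq:connected}
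\pi(a,V)\le2e^{-c_1/\Ce(a,V)}\qquad\text{for every connected set }V\not\ni a .
\end{equation}
Contracting a general set may destroy planarity, so we cover it by connected sets instead.

\begin{proof}[Proof of Theorem~\ref{thm:resistance}]
We have $\P(a\leftrightarrow B)\le\pi(a,B)/2$. By Lemma~\ref{lem:slab}, it therefore suffices to show that $\pi(a,B)\le1/2$ whenever $\eps:=\Ce(a,B)$ is smaller than a universal constant. We may assume that $G$ is connected and $0<\eps<1$.

Let $\phi$ attain $\Ce(a,B)$. Give each edge $xy$ the length $|\phi(x)-\phi(y)|$, and let $d$ be the resulting path pseudometric. Then $d(a,b)\ge1$ for all $b\in B$. For $b\in B$ and $j\ge0$, put $r_j:=4^{-j}$ and
\[
\psi_{b,j}:=\min\{d(b,\cdot),r_j\},\qquad x_j(b):=\En(\psi_{b,j})/r_j^2,\qquad V_j(b):=\{d(b,\cdot)\le r_j/2\}.
\]
The set $V_j(b)$ is connected and omits $a$. The test function $\min\{1,\,2-2\psi_{b,j}/r_j\}$ gives $\Ce(a,V_j(b))\le4x_j(b)$.

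We have $x_0(b)\le\eps$. For large $j$, the function $\psi_{b,j}$ takes exactly the two values $0$ and $r_j$, so $x_j(b)\ge1$. Hence there is a least $j=j(b)\ge0$ with $x_{j+1}(b)>2^{-(j+1)}\eps$. For this $j$ we have $x_j(b)\le2^{-j}\eps$. Using \eqref{eq:connected}, we get
\[
\pi(a,V_j(b))\le2\exp\Big(-\frac{c_12^j}{4\eps}\Big),\qquad \En(\psi_{b,j+1})>32^{-(j+1)}\eps .
\]

For each $j$, choose a maximal subset $N_j$ of $\{b\in B: j(b)=j\}$ with mutual distances greater than $r_j/2$. The sets $V_j(b)$ with $j\ge0$ and $b\in N_j$ cover $B$. For fixed $j$, the sets $\{d(b,\cdot)<r_{j+1}\}$ with $b\in N_j$ are disjoint. So each edge contributes to at most two of the energies $\En(\psi_{b,j+1})$, each time by at most its squared length. These energies thus add up to at most $2\eps$, and $|N_j|\le2\cdot32^{j+1}$. Consequently
\[
\pi(a,B)\le\sum_{j\ge0}4\cdot32^{j+1}\exp\Big(-\frac{c_12^j}{4\eps}\Big),
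\]
which tends to $0$ with $\eps$.
\end{proof}

\section{Percolation on circle packings}\label{sec:packings}

We turn to Theorem~\ref{thm:packing}. For $x\in\R^2$ and $0<R<R'$, let $A(x,R,R')$ be the event that the union of some finite path of open disks meets both circles of radii $R$ and $R'$ about $x$. By passing to a minimal subpath, we may use only disks meeting the closed annulus between these circles. In particular, the event depends only on such disks.

\begin{lemma}\label{lem:annulus}
For every $\Delta\ge1$ there is $\kappa=\kappa(\Delta)\in(0,1/2)$ such that $\P(A(x,R,4R))\le1-\kappa$ whenever
\begin{equation}\label{eq:local}
\sum_{s\subset B(x,5R)}\deg(s)\rad(s)^2\le25\Delta R^2 .
\end{equation}
Condition \eqref{eq:local} holds for all $x$ and $R$ if the degrees are at most $\Delta$.
\end{lemma}

\begin{proof}
The last assertion follows by comparing areas. For the first, monotone convergence allows us to assume that $\S$ is finite and that all its disks meet the annulus. Each disk of diameter greater than $R/2$ contains a disk of diameter $R/2$ lying in $B(x,5R)$. So there are at most $400$ of them, and with probability at least $2^{-400}$ they are all closed.

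The other disks lie in $B(x,5R)$. Draw their tangency graph by joining centers with segments, which have length at most $R/2$. Keep the part of the drawing in $\{2R<|y-x|<3R\}$, and collapse the inner and outer boundary circles to vertices $a$ and $b$. Discard loops and repeated edges. The result is a planar graph in which $a$ and $b$ are non-adjacent. The test function $|y-x|/R-2$ gives
\[
\Ce(a,b)\le\frac1{R^2}\sum_{ss'}(\rad(s)+\rad(s'))^2\le\frac2{R^2}\sum_s\deg(s)\rad(s)^2\le50\Delta .
\]
If the large disks are closed and $A(x,R,4R)$ occurs, then $a$ is joined to $b$ through open vertices. By Proposition~\ref{prop:two} we may take $\kappa=2^{-400}c(50\Delta)$.
\end{proof}

\subsection{The parameter $1/2$}

Assume \eqref{eq:average}. Then for some $\Delta$, condition \eqref{eq:local} holds at $x=0$ for arbitrarily large $R$. The disks meeting a given ball have bounded diameters, by the area argument just used. We can therefore choose such radii $R_1<R_2<\cdots$ so that $s_0\subset B(0,R_1)$ and no disk meets two of the annuli $\{R_n\le|y|\le4R_n\}$. The events $A(0,R_n,4R_n)$ are then independent. Each has probability at most $1-\kappa$ and contains $E(s_0,\infty)$. This proves \eqref{eq:main1}.

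From now on the degrees are at most $\Delta$ and, after scaling, $D=1$. The events $A(x,8^j,4\cdot8^j)$ with $j\ge0$ are independent, and $A(x,1,r)$ implies at least $\log_8r-1$ of them. With $\beta:=-\log_8(1-\kappa)$ we obtain
\begin{equation}\label{eq:arm}
\P(A(x,1,r))\le2r^{-\beta}\qquad(r>1).
\end{equation}
Taking $x$ to be the center of $s_0$ gives the first bound in \eqref{eq:main2}, which is trivial for $r\le1$.

\subsection{Parameters below $1/2$}

We combine a sharp threshold theorem with coarse graining, in the manner of~\cite{BR06}. Talagrand~\cite{T94} proved that there is a universal $c_0>0$ such that every increasing event $A$ depending on finitely many sites satisfies
\begin{equation}\label{eq:talagrand}
\frac{d}{dq}\P_q(A)\ge c_0\,\P_q(A)(1-\P_q(A))\log\frac1{\max_s\P_q(s\text{ is pivotal for }A)} .
\end{equation}

Fix $p<1/2$. Our bounds will be uniform in the packing, so we may take $\S$ finite. Let $L\ge2$ be large and put $A:=A(x,L,4L)$. If a disk with center $y$ is pivotal for $A$, then an open path leads from one of its neighbors to distance at least $L$ from $y$. Hence $A(y,1,L)$ occurs. By \eqref{eq:arm} and monotonicity, this has probability at most $2L^{-\beta}$ for every $q\le1/2$.

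Unless $A$ is empty, \eqref{eq:talagrand} is a lower bound on the derivative of $\log\frac{\P_q(A)}{1-\P_q(A)}$. Integrating over $[p,1/2]$ and using Lemma~\ref{lem:annulus} gives
\[
\P_p(A)\le\kappa^{-1}\,(2L^{-\beta})^{c_0(1/2-p)} .
\]
Fix $L=L(p,\Delta)$ so that the right side is at most $(8e)^{-100}$.

Tile the plane by closed squares of side $L$ centered at the points of $L\Z^2$. Call the tile centered at $x$ \emph{bad} if $A(x,L,4L)$ occurs. Tiles whose centers are congruent modulo $10L\Z^2$ are bad independently. Any $n$ distinct tiles include at least $n/100$ from one congruence class, so they are all bad with probability at most $(8e)^{-n}$.

For a tile $S$ and $r>8L$, let $F(S,r)$ be the event that the union of some open path contains two points at distance at least $r$, one of them in $S$. Every tile meeting such a union is bad. Among these tiles there is a self-avoiding sequence of $n:=\lceil r/(2L)\rceil$ tiles which starts at $S$ and in which consecutive tiles touch. There are at most $8^n$ such sequences, so
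\begin{equation}\label{eq:tile}
\P_p(F(S,r))\le e^{-r/(2L)}\qquad(r>8L).
\end{equation}
If $S$ contains the center of $s_0$, then $E(s_0,r)\subset F(S,r)$. For $r\le8L$ we simply use $\P_p(E(s_0,r))\le p\le e^{-r/(16L)}$. So the second bound in \eqref{eq:main2} holds with $f(p,\Delta)=1/(16L)$, and Theorem~\ref{thm:packing} is proved. \qed

\section{Infinite clusters and crossings}

Here we derive the three corollaries. We use the standard fact that a finite cluster in a plane triangulation is surrounded by a closed cycle. Also, by Kolmogorov's zero-one law, an infinite cluster exists almost surely once it exists with positive probability.

\subsection{Proof of Corollary~\ref{cor:pc}}

An infinite cluster contains an infinite self-avoiding path, and such a path tends to infinity because $\S$ triangulates the plane. By \eqref{eq:main1}, there is no infinite cluster at $p=1/2$.

Let $p>1/2$ and scale so that $D=1$. We apply \eqref{eq:tile}, which extends to infinite packings by monotone convergence, to the closed disks. A cycle surrounding $B(0,R)$ meets the horizontal axis at a point $(u,0)$ with $u\ge R$, and also meets the negative horizontal axis. Sum over the tile, centered at $(kL,0)$, that contains $(u,0)$. For large $R$, a closed cycle of this kind has probability at most
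\[
\sum_{k\ge R/L-1}e^{-(k-1)/2}<1 .
\]
Let $K$ be the finite set of vertices of the triangles meeting $B(0,R)$. By Harris's inequality, with positive probability $K$ is open and there is no such cycle. The cluster of $K$ is then infinite. \qed

\subsection{Proof of Corollary~\ref{cor:type}}

For (1), apply Theorem~\ref{thm:resistance} to the graph ball of radius $n$ about a vertex $a$, with $B$ the set of vertices at distance $n$. Recurrence means that $\Res(a,B)\to\infty$, so the cluster of $a$ is almost surely finite.

For (2), we use two facts from \cite[Chapter 2]{LP16}. Transience of bounded degree graphs is invariant under rough isometries, and a transient graph carries a unit flow of finite energy from any vertex to infinity. The dual of $G$ is roughly isometric to $G$, so it carries such a flow from a face $f_0$. Transferring the flow to the edges of $G$ gives a form $\theta$ of finite energy, with circulation $1$ around $f_0$ and $0$ around all other faces.

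Take a large graph ball containing the vertices of $f_0$, and add to it the finite components of its complement. This gives a finite connected set $K$ such that $G-K$ is connected and $\theta$ has energy at most $1/32$ on $G-K$.

Let $H$ be a finite connected subgraph of $G-K$ containing a cycle around $f_0$. Each bounded face of $H$ is a union of finitely many faces of $G$. So the circulation of $\theta$ is $1$ around the face of $H$ containing $f_0$, is $0$ around the other bounded faces, and hence is $-1$ around the unbounded face. By Proposition~\ref{prop:cycle}, with the two states interchanged, $H$ contains a closed cycle around $f_0$ with probability at most $1/2$.

Exhausting $G-K$ by such subgraphs, we find that with probability at least $1/2$ it contains no closed cycle around $f_0$. Independently, $K$ is open with positive probability. When both events occur, the cluster of $K$ is infinite. \qed

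\subsection{Proof of Corollary~\ref{cor:tiling}}

To the adjacency graph of the tiling, add a vertex $a$ joined to the squares touching the bottom side, and a vertex $b$ joined to those touching the top side. The resulting graph is planar. Let $\phi$ be the height of the center of a square, with $\phi(a)=0$ and $\phi(b)=1$. Adjacent squares of sides $l,l'$ contribute at most $(l^2+l'^2)/2$ to $\En(\phi)$, and an edge to $a$ or $b$ contributes $l^2/4$. As the areas sum to $1$, we get $\Ce(a,b)\le(\Delta+1)/2$. By Proposition~\ref{prop:two}, with probability at least $c((\Delta+1)/2)$ there is no closed top-bottom crossing. In that case there is an open left-right crossing. \qed

\section{Discussion and open questions}

\subsection{Unbounded degrees}

In the proof of Theorem~\ref{thm:packing}, the degrees enter only through the conductance estimate in Lemma~\ref{lem:annulus}. A large disk with many tiny neighbors can conduct very well, so this estimate has no counterpart for general packings. For those, we know of no improvement on the parameter in~\cite{P20}.

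The natural substitute for the conductance is the \emph{vertex modulus}. This is the infimum of $\sum_v m(v)^2$ over all weights $m\ge0$ that give every crossing total weight at least $1$. A positive answer to the following question would remove the degree assumption from Theorem~\ref{thm:packing} and Corollary~\ref{cor:tiling}.

\begin{ques}
Does Proposition~\ref{prop:two} hold with $\Ce(a,b)$ replaced by the vertex modulus?
\end{ques}

\subsection{Other shapes}

Section~\ref{sec:packings} applies equally to packings of ellipses of bounded aspect ratio. One draws each edge through the point of tangency, and only the constants in the area estimates change. Thus \cite[Conjecture 8.3]{P20} also holds for packings of bounded degree, with a rate depending on the degree bound.

\subsection{Scaling limits}

Our estimates express a coarse form of conformal invariance, and they do not identify any limiting crossing probability. Cardy's formula was recently announced for annealed Poisson--Voronoi percolation~\cite{O26}. We know that work only through its abstract and have not compared the methods. It would be interesting to know whether Proposition~\ref{prop:key} can help to identify scaling limits on deterministic circle packings.

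\end{document}
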